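\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\frakB}{\mathfrak B}
\newcommand{\frakD}{\mathfrak D}
\newcommand{\frakH}{\mathfrak H}
\newcommand{\frakN}{\mathfrak N}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\frakq}{\mathfrak q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
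\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title[A Shimura threefold fibred over two Shimura curves]{A Shimura threefold fibred over two Shimura curves of genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a cocompact congruence lattice in $\PU(3,1)$ that maps onto a product of two Fuchsian groups with finitely generated kernel. It follows that a spectral gap and a bound on the number of generators do not bound the volume of a compact ball quotient. We also show that Shimura curves from infinitely many commensurability classes cover one curve of genus two.
\end{abstract}

\maketitle

A Shimura curve of small genus has small area. Selberg's theorem bounds the first eigenvalue $\lambda_1$ of the Laplacian from below, and Zograf \cite{Zograf} showed that a hyperbolic surface with bounded genus and large area has small $\lambda_1$. Long, Maclachlan, and Reid \cite{LMR} deduced that the congruence arithmetic Fuchsian groups of a given genus fall into finitely many conjugacy classes, and Voight \cite{Voight} used the same inequality to list the $858$ curves $X_0^\frakD(\frakN)$ of genus at most two.

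One would like to know how far this principle extends beyond curves. In higher dimension, a natural substitute for the genus is the \emph{rank} $\rk \pi_1$, the least number of generators of the fundamental group. With this substitution the principle survives in real dimension three.

\begin{thm*}[Biringer-Souto \cite{BS}]
Given $R,\delta,k>0$, only finitely many closed hyperbolic $3$-manifolds have injectivity radius at least $R$, first eigenvalue $\lambda_1 \geq \delta$, and $\rk \pi_1 \leq k$.
\end{thm*}

Among Shimura varieties, the place to look is the quotients of the complex ball $\frakB^n$, since these are the ones of real rank one. Here a few maps to varieties of smaller dimension are known. Some of the surfaces of Livn\'e \cite{Livne} and Hirzebruch \cite{Hirzebruch} fibre over curves, and Kapovich \cite{Kapovich} studied the finitely generated normal subgroups that arise from such fibrations. Deraux \cite{Deraux} found a compact threefold that maps onto a hyperbolic curve. The work closest to ours is that of Deroin and March\'e \cite{DM}, who used quantum representations over the fifth cyclotomic field to map a compact quotient of $\frakB^3$ onto one of $\frakB^2$. In all these examples the target is again a ball quotient, and in those of Llosa Isenrich and Py \cite{LP} the quotient group is $\Z$.

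In this article we find an example in which the target is a product. Let $\zeta=e^{2\pi i/5}$ and $\varepsilon=(\sqrt5-1)/2$. Let $\Gamma \subset \PU(3,1)$ be the principal congruence group of level $1-\zeta$ attached to the Hermitian form
\[ -\varepsilon|x_0|^2+|x_1|^2+|x_2|^2+|x_3|^2 \]
over $\Z[\zeta]$; it is a cocompact lattice. Let $\Delta$ be the triangle group of signature $(0;5,5,5)$, which uniformizes a Shimura curve of genus zero over $\Q(\sqrt5)$. Our main theorem is the following.

\begin{thmA}
There is an exact sequence
\[ 1 \to N \to \Gamma \xrightarrow{\rho} \Delta \times \Delta \to 1 \]
in which $N$ is finitely generated. The map $\rho$ is induced by a holomorphic map $\Gamma \backslash \frakB^3 \to \PP^1 \times \PP^1$.
\end{thmA}

Rips \cite{Rips} produced sequences of this shape with small cancellation groups in the middle. Having one with a lattice in the middle, we can transport the fibre products of Mihailova \cite{Mihailova} into complex hyperbolic geometry. Selberg's theorem for $\Delta$ then works against the finiteness principle.

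\begin{thmB}\
\begin{enumerate}
\item[(a)] For every $R>0$ there are $\delta,k>0$ and compact complex hyperbolic manifolds of complex dimension $3$ and arbitrarily large volume that have injectivity radius at least $R$, first eigenvalue $\lambda_1 \geq \delta$, and $\rk \pi_1 \leq k$.
\item[(b)] There is a decreasing chain of torsion-free normal subgroups $\Gamma_{(i)}$ of finite index in $\Gamma$, with trivial intersection, such that $\inf_i \lambda_1(\Gamma_{(i)} \backslash \frakB^3)>0$ and $\rk \Gamma_{(i)} \leq [\Gamma:\Gamma_{(i)}]^{1/2}$.
\item[(c)] No algorithm decides whether a finite subset of $\Gamma$ generates a lattice, and $\Gamma$ has a finitely generated subgroup with unsolvable membership problem.
\end{enumerate}
\end{thmB}

The same geometry says something about Shimura curves themselves. Although only finitely many commensurability classes contain a congruence curve of genus two, infinitely many contain a congruence curve that covers one.

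\begin{thmC}
Let $B$ be a quaternion algebra over $\Q(\sqrt5)$ that is split at exactly one real place and is split by $\Q(\zeta)$. Then some congruence Shimura curve attached to $B$ maps onto the curve $y^2=x^5+1$.
\end{thmC}

We proceed as follows. In \S 1 we recall Hirzebruch's surface and describe the copies of it that lie in our threefold. In \S 2 we assemble these copies into the singular fibres of maps to $\PP^1$, by a calculation over $\F_5$. In \S 3 we combine two such maps and prove Theorem A. Theorems B and C are proved in \S 4 and \S 5, and \S 6 records what is left open.

\section{Notation and background}

In this section we define the varieties $X_2$ and $X_3$ and describe their mirrors. We use strong approximation for special unitary groups \cite[Theorem 7.12]{PR} and the local theory of Hermitian lattices \cite{Jacobowitz}.

Let $F=\Q(\sqrt5)$, $E=\Q(\zeta)$, and $\frakp=(1-\zeta)$. Then $\Z_E/\frakp=\F_5$, and $\varepsilon=\zeta+\zeta^{-1} \equiv 2 \pmod{\frakp}$. For $n=2,3$, give $L_n=\Z_E^{n+1}$ the unimodular form
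\[ \la x,y \ra=-\varepsilon x_0\overline{y}_0+x_1\overline{y}_1+\dots+x_n\overline{y}_n. \]
It has signature $(n,1)$ at the given real place of $F$ and is positive definite at the other. Its reduction is the space $V_n=\F_5^{n+1}$ with the symmetric form
\[ (x,y)=3x_0y_0+x_1y_1+\dots+x_ny_n \]
and standard basis $e_0,\dots,e_n$. Let $\frakB^n$ be the ball of negative complex lines, and let $\Gamma_n \subset \PU(n,1)$ be the image of $\{g \in \UU(L_n) : g \equiv 1 \bmod \frakp\}$. The quotient $X_n=\Gamma_n \backslash \frakB^n$ is a normal projective variety.

We abbreviate $L=L_3$, $V=V_3$, $\Gamma=\Gamma_3$, and $X=X_3$. A matrix $g \in \UU(L)$ with $g \equiv 1 \bmod \frakp$ has determinant a power of $\zeta$, so exactly one of its multiples $\zeta^j g$ has determinant $1$. We may therefore identify $\Gamma$ with the subgroup of level $\frakp$ in $\SU(L)$.

A \emph{root} is a vector $x \in L_n$ with $\la x,x \ra=1$. Its \emph{mirror} is $x^\perp \cap \frakB^n$, the fixed set of the reflection
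\[ r_x(z)=z+(\zeta-1)\la z,x \ra x. \]
This reflection has order $5$ and generates the pointwise stabilizer of the mirror in $\Gamma_n$. A \emph{label} is a vector $y \in V_n$ with $(y,y)=1$, taken up to sign. Reduction modulo $\frakp$ assigns a label to every mirror.

The surface $X_2$ is the orbifold underlying one of Hirzebruch's examples \cite{Hirzebruch}. The following description is due to Yamazaki and Yoshida \cite{YY}; see also Kond\=o \cite[\S\S 6.4--6.6 and Theorem 6.10]{Kondo}.

\begin{prop} \label{YY}
The surface $X_2$ is the quintic del Pezzo surface $Z$, and $\frakB^2 \to Z$ is branched exactly along the ten lines of $Z$, with order $5$. The lines are the images of the mirrors, and this gives a bijection between the lines and the labels in $V_2$. The reflections $r_x$ generate $\Gamma_2$.
\end{prop}

It is convenient to use a model of $V_2$ in which the symmetric group $S_5$ is visible. Let
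\[ W=\{t \in \F_5^5 : \textstyle\sum_i t_i=0\}/\F_5(1,1,1,1,1), \qquad (t,t')=3\textstyle\sum_i t_it_i'. \]
Let $\alpha_{ij} \in W$ have entries $1$ and $-1$ in positions $i$ and $j$, and $0$ elsewhere. The Gram determinant of $\alpha_{12},\alpha_{23},\alpha_{34}$ is $3^3 \cdot 4=3$, so $W \cong V_2$. The nonzero $S_5$-orbits in $W$ are those of
\begin{equation} \label{orbits}
(1,2,3,4,0), \qquad c\,(0,0,0,1,-1), \qquad c\,(1,1,-1,-1,0) \qquad (c=1,2).
\end{equation}
Indeed these vectors have norms $0$, $c^2$, and $2c^2$, and their orbits account for $24+2 \cdot 20+2 \cdot 30=124$ elements. In particular the labels are the $\pm\alpha_{ij}$. We write $\ell_{ij}$ for the corresponding lines of $Z$.

Two distinct mirrors that meet have orthogonal roots. For the roots then span a plane that is positive definite at both real places, so their inner product is an algebraic integer all of whose conjugates have absolute value less than $1$. Each line of $Z$ meets three others, and hence $\ell_{ij}$ meets $\ell_{km}$ precisely when $\{i,j\}$ and $\{k,m\}$ are disjoint. Thus our indexing is the usual one for the boundary of $Z=\overline{M}_{0,5}$.

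We recall three standard facts about $Z$. First,
\begin{equation} \label{canonical}
-K_Z \equiv \tfrac12\textstyle\sum_{i<j} \ell_{ij} \equiv 2\ell_{45}+\ell_{12}+\ell_{13}+\ell_{23} \equiv \ell_{13}+\ell_{24}+\ell_{35}+\ell_{14}+\ell_{25},
\end{equation}
since each of these classes has degree $1$ on every line. Second, $Z$ has five conic bundles $Z \to \PP^1$, permuted by $S_5$; one of them has singular fibres
\begin{equation} \label{conics}
\ell_{12}+\ell_{34}, \qquad \ell_{13}+\ell_{24}, \qquad \ell_{14}+\ell_{23}
\end{equation}
and has the lines $\ell_{i5}$ as sections. Third, any two distinct conic bundles define a birational morphism $Z \to \PP^1 \times \PP^1$. It contracts three lines, maps six lines onto the six rulings over the singular values, and maps the last line onto the graph of an automorphism of $\PP^1$.

We now pass to dimension three.

\begin{lem} \label{mirrors}
The map $\UU(L) \to \OO(V)$ is surjective. For each label $y \in V$, the mirrors with label $y$ form one $\Gamma$-orbit, and their image $M_y \subset X$ is the bijective image of a morphism $Z \to X$. For distinct labels $y,y'$, the intersection $M_y \cap M_{y'}$ is empty unless $(y,y')=0$, in which case it is the line of $M_y$ with label $y' \in y^\perp \cong W$.
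\end{lem}

\begin{proof}
At $\frakp$, an isometry between the reductions of two unimodular lattices lifts to the lattices: lift an orthogonal basis, and rescale it using the fact that $1$-units are squares. Strong approximation then shows that $\SU(L)$ maps onto $\SO(V)$. Changing the sign of one coordinate gives the other coset in $\OO(V)$. By Witt's theorem, every label is the reduction of a root.

Let $x \equiv x' \pmod{\frakp}$ be roots. At every finite place there is an isometry of the completion of $L$ that takes $x$ to $x'$. Away from $\frakp$ this holds because unimodular lattices are determined by their rank. At $\frakp$ it holds by the previous paragraph, and the isometry can be taken $\equiv 1 \bmod \frakp$. Composing with reflections of $x^\perp$, we may assume that these isometries have determinant $1$. Choose $g \in \SU(L \otimes E)$ with $gx=x'$. By strong approximation for $\SU(x^\perp)$, there is an $h$ fixing $x$ with $gh \in \Gamma$. So $x$ and $x'$ are $\Gamma$-equivalent.

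It follows that $\UU(L)$ is transitive on roots. Hence $x^\perp \cap L \cong L_2$, the stabilizer of the mirror in $\Gamma$ acts on it as $\Gamma_2$, and we obtain a surjection $Z \to M_y$. Two roots with the same label are not orthogonal, so their mirrors are equal or disjoint. The surjection is therefore injective. The last assertion follows from Proposition \ref{YY}, because the other mirrors that meet the mirror of $x$ are those of the roots in $x^\perp$.
\end{proof}

Finally, we identify $\Delta$. For $\frakD=(\sqrt5)$, the group $\Gamma_0^\frakD(1)$ has signature $(0;3,3,5)$ \cite[Table 4.2]{Voight}. Its commutator subgroup has index $3$ and signature $(0;5,5,5)$, so it is $\Delta$. It is a congruence group, being the kernel of the reduction map onto $\{a \in \F_{25} : a^6=1\}/\{\pm1\}$. For an ideal $\frakN$ of $\Z_F$, put $\Delta(\frakN)=\Delta \cap \Gamma^\frakD(\frakN)$. These groups satisfy $\lambda_1 \geq 3/16$, by the work of Selberg, Jacquet-Langlands, and Vign\'eras; see \cite[\S 1]{Voight}. We take the three cone points of $\Delta \backslash \frakH=\PP^1$ to be $0$, $1$, and $-1$.

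\section{Fibrations}

In this section, we attach a map $\varphi_v:X \to \PP^1$ to each $v \in V$ with $(v,v)=1$. It is obtained from the following theorem.

\begin{thm}[Totaro {\cite[Theorem 2.1]{Totaro}}] \label{totaro}
On a smooth complex projective variety, let $D_1,\dots,D_r$ with $r \geq 3$ be nonzero, connected, pairwise disjoint effective divisors whose rational cohomology classes are proportional. Then there is a unique map with connected fibres onto a smooth curve such that each $D_i$ is a rational multiple of a fibre.
\end{thm}

Fix $v$. We say that a label $y \neq \pm v$ has \emph{type} $0$, $1$, or $2$ according as $(v,y)$ is $0$, $\pm1$, or $\pm2$. The projection $t=v-(v,y)y$ of $v$ to $y^\perp \cong W$ has norm $1-(v,y)^2$, so by (\ref{orbits}) it is determined up to $S_5$ by the type of $y$. The types of the labels orthogonal to $y$ can then be read off from $(v,\alpha_{ij})=3(t_i-t_j)$. The result is the following table, where $ij$ stands for $\alpha_{ij}$.

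\begin{center}
\begin{small}
\begin{tabular}{c|c|c|c|c|c}
$y$ & $t$ & $\pm v$ & type $0$ & type $1$ & type $2$ \\
\hline
\rule{0pt}{2.5ex}$\pm v$ & $0$ & -- & all & -- & -- \\
type $0$ & $(0,0,0,1,-1)$ & $45$ & $12,13,23$ & -- & the rest \\
type $1$ & $(1,2,3,4,0)$ & -- & -- & $13,24,35,14,25$ & the rest \\
type $2$ & $(1,1,-1,-1,0)$ & -- & $12,34$ & $13,24,14,23$ & the rest
\end{tabular}
\end{small} \\[1ex]
\textbf{Table 1}: The labels of the ten lines on $M_y$
\end{center}

The labels of type $1$ divide into two families. Each is uniquely $\pm(v+u)$ with $u$ a nonzero isotropic vector of $v^\perp$. Fix an isometry $v^\perp \cong W$. By (\ref{orbits}), $u$ is a bijection $\{1,\dots,5\} \to \F_5$, defined up to adding a constant. Translations of $\F_5$ are even permutations, so $u$ has a well-defined parity. We call this the \emph{sign} of the label. For a label $w$, let $s_w \in \OO(V)$ be the reflection in $w$.

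\begin{lem} \label{sign}
Orthogonal labels of type $1$ have the same sign. The reflection $s_v$ preserves signs, and $s_w$ reverses them if $w$ has type $0$.
\end{lem}

\begin{proof}
Let $u'=\sigma \circ u$, where $\sigma$ is a permutation of $\F_5$. There are $20$ permutations $ax+b$ and $100$ permutations $a(x+c)^3+b$ with $a \neq 0$, and these are all. The inner product $(u,u')=3\sum_{x \in \F_5} x\sigma(x)$ equals $0$ in the first case and $-3a$ in the second. Now $v+u$ and $v+u'$ are orthogonal if and only if $(u,u')=-1$, that is, if and only if $\sigma$ is cubic with $a=2$. Cubing is a transposition and doubling is a $4$-cycle, so such a $\sigma$ is even.

The reflection $s_v$ takes $\pm(v+u)$ to $\pm(v-u)$, and $x \mapsto -x$ is even. If $w$ has type $0$, then $w=\pm\alpha_{ij}$ in $v^\perp$, and $s_w$ transposes two entries of $u$.
\end{proof}

Define
\[ D_0=2M_v+\sum_{y \text{ of type } 0} M_y, \]
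and let $D_1$ and $D_{-1}$ be the sums of the $M_y$ over the labels of type $1$ with even and odd sign, respectively. By Table 1 and Lemmas \ref{mirrors} and \ref{sign}, these three divisors are pairwise disjoint. Note that $\OO(V)$ acts on $X$, by Lemma \ref{mirrors}.

\begin{prop} \label{fibration}
There is a morphism $\varphi_v:X \to \PP^1$ with connected fibres and the following properties.
\begin{enumerate}
\item[(a)] For $b \in \{0,1,-1\}$, the set $\varphi_v^{-1}(b)$ is the support of $D_b$.
\item[(b)] If $y$ has type $2$, then $\varphi_v$ restricts on $M_y$ to a conic bundle with singular values $0,1,-1$.
\item[(c)] We have $\varphi_v \circ s_v=\varphi_v$, and $\varphi_v \circ s_w=-\varphi_v$ if $w$ has type $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X' \to X$ be the cover given by a torsion-free normal subgroup of finite index. Let $M_y'$ be the reduced preimage of $M_y$, and form $D_b'$ from the $M_y'$ with the same coefficients as $D_b$.

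A component $S$ of $M_y'$ is a smooth totally geodesic surface, and the map $q:S \to Z$ is branched with order $5$ along the ten lines. By (\ref{canonical}),
\[ K_S \equiv q^*\bigl(K_Z+\tfrac45\textstyle\sum \ell_{ij}\bigr) \equiv -\tfrac35\, q^*K_Z. \]
The canonical bundle of $\frakB^n$ is the $(n+1)$st power of the tautological line bundle, so $K_{X'}|_S \equiv \frac43 K_S$. Adjunction gives
\[ S|_S \equiv -\tfrac13 K_S \equiv \tfrac15\, q^*K_Z. \]
If $y'$ is orthogonal to $y$ and labels the line $\ell$, then $M_{y'}'$ meets $S$ transversally, so $M_{y'}'|_S=\frac15 q^*\ell$. Suppose now that $S$ is a component of $D_b'$. According to the first three rows of Table 1, the class of $5D_b'|_S$ is the pullback of one of
\[ 2K_Z+\textstyle\sum \ell_{ij}, \quad K_Z+2\ell_{45}+\ell_{12}+\ell_{13}+\ell_{23}, \quad K_Z+\ell_{13}+\ell_{24}+\ell_{35}+\ell_{14}+\ell_{25}. \]
All three vanish numerically, by (\ref{canonical}).

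Consider the connected components of $D_0',D_1',D_{-1}'$. On a general smooth hyperplane section of $X'$ they cut out pairwise disjoint, nonzero effective divisors of self-intersection zero. By the Hodge index theorem these have proportional classes, and by the Lefschetz hyperplane theorem the same is true on $X'$. So Theorem \ref{totaro} applies. By uniqueness, the resulting map is equivariant for the deck group of $X' \to X$. It descends to a map $\varphi_v:X \to C$ with connected fibres onto a smooth curve, and the support of each $D_b$ is a union of fibres.

Let $y$ have type $2$. Such labels exist, by the second row of Table 1. By the last row, $D_0$ meets $M_y$ in $\ell_{12}+\ell_{34}$. By Lemma \ref{sign}, the labels $13$ and $24$ have one sign, and their images $23$ and $14$ under the reflection in the label $12$ have the other. Thus the three divisors $D_b$ meet $M_y$ in the three fibres (\ref{conics}). It follows that $\varphi_v$ is nonconstant on $M_y$ and contracts a conic, so that it factors through the conic bundle as $Z \to \PP^1 \to C$. Hence $C \cong \PP^1$, and each $\varphi_v(D_b)$ is a single point over which $\PP^1 \to C$ is totally ramified. By Riemann-Hurwitz, a self-map of $\PP^1$ with three such points has degree $1$. We choose the coordinate on $C$ with $\varphi_v(D_b)=b$, and this proves (a) and (b).

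Let $s$ be one of the reflections in (c). It preserves $D_0$. Every other fibre of $\varphi_v \circ s$ is connected and misses $D_0$, so $\varphi_v$ contracts it. Therefore $\varphi_v \circ s$ and $\varphi_v$ differ by an automorphism of $\PP^1$. Lemma \ref{sign} gives the values of this automorphism at $0,1,-1$, and (c) follows.
\end{proof}

For $b \in \{0,1,-1\}$, the pullback of $\varphi_v-b$ to $\frakB^3$ vanishes only along mirrors. It is invariant under the reflections $r_x$, so its orders of vanishing are divisible by $5$, and it has holomorphic fifth roots near its zeros. Since $\frakB^3$ is simply connected, $\varphi_v$ lifts to a holomorphic map $\frakB^3 \to \frakH$. This lift is equivariant for a homomorphism
\[ \rho_v:\Gamma \to \Delta. \]

\section{The kernel}

In this section, we prove Theorem A for the homomorphism $\rho=(\rho_{e_1},\rho_{e_2})$, which is induced by
\[ \Phi=(\varphi_{e_1},\varphi_{e_2}):X \to \PP^1 \times \PP^1. \]
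The argument is an orbifold form of a lemma of Nori \cite[Lemma 1.5]{Nori}. Let $\Theta \subset \PP^1 \times \PP^1$ be the union of the six rulings on which a coordinate is $0$, $1$, or $-1$. The point is to exclude multiple fibres of $\Phi$ along any curve outside $\Theta$. One surface $M_y$ does this with one exceptional curve, and a second surface removes the exception.

\begin{lem} \label{sections}
There are two labels $y$ such that $\Phi|_{M_y}$ is the birational morphism defined by two distinct conic bundles, and such that the two resulting graphs in $\PP^1 \times \PP^1$ are different.
\end{lem}

\begin{proof}
The vector $y=(1,2,2,0)$ has norm $3+4+4=1$, and it has type $2$ for both $e_1$ and $e_2$. So both coordinates of $\Phi$ restrict to conic bundles on $M_y$. The fibre over $0$ of the first consists of the two lines whose labels are orthogonal to $y$ and $e_1$, namely $e_3$ and $(2,0,2,0)$. For the second, the labels are $e_3$ and $(2,2,0,0)$. These two fibres are different and share a line, so the conic bundles are distinct.

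Let $\{(z,\iota(z))\}$ be the resulting graph. By Proposition \ref{fibration}(c) we have $\Phi \circ s_{e_2}=(-\varphi_{e_1},\varphi_{e_2})$. Hence the label $s_{e_2}(y)$ has the same properties as $y$, and its graph is $\{(-z,\iota(z))\}$, which is a different curve.
\end{proof}

\begin{proof}[Proof of Theorem A]
Since $\Phi$ is birational on a surface $M_y$, the finite part of its Stein factorization has degree $1$. As $X$ is normal, the general fibre of $\Phi$ is thus an irreducible curve.

Let $X^0 \subset X$ be the image of the set of points of $\frakB^3$ with trivial stabilizer. By Verdier's theorem \cite[Corollaire 5.1]{Verdier}, there is a curve containing $\Theta$, with complement $U \subset \PP^1 \times \PP^1$, such that $X^0_U=X^0 \cap \Phi^{-1}(U)$ is a locally trivial fibration over $U$. Its fibre $T$ is a connected algebraic curve, so $\pi_1(T)$ is finitely generated, and
\[ \pi_1(T) \to \pi_1(X^0_U) \to \pi_1(U) \to 1 \]
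is exact. The preimage of $X^0_U$ in $\frakB^3$ is the complement of a proper analytic subset, hence is connected. So $\pi_1(X^0_U) \to \Gamma$ is surjective. The image $N$ of $\pi_1(T)$ is then a finitely generated normal subgroup of $\Gamma$, and we obtain maps
\[ \pi_1(U) \twoheadrightarrow \Gamma/N \xrightarrow{\rho} \Delta \times \Delta. \]
By the construction of $\rho$, the composite is the natural surjection of $\pi_1(U)$ onto the orbifold fundamental group $\Delta \times \Delta$. Its kernel is normally generated by the elements $\mu_C^{e(C)}$. Here $C$ runs over the irreducible curves in the complement of $U$, the loop $\mu_C$ is a meridian of $C$, and $e(C)$ is $5$ if $C \subset \Theta$ and $1$ otherwise. It remains to show that these elements are already trivial in $\Gamma/N$.

Given $C$, use Lemma \ref{sections} to choose $M_y$ so that its graph is not $C$. Above a general point of $C$ there is one point of $M_y$, and the map $Z \to \PP^1 \times \PP^1$ is a local isomorphism there. If $C \not\subset \Theta$, this point lies on no line of $Z$. If $C \subset \Theta$, it lies on exactly one line, which maps onto $C$. By Proposition \ref{YY}, in either case $\mu_C^{e(C)}$ is the image of a \emph{closed} loop in a mirror $\frakB^2 \subset \frakB^3$.

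The points of $\frakB^3$ with nontrivial stabilizer form a set of real codimension at least $2$, so we may perturb this loop slightly to avoid them. It then projects to a loop in $X^0_U$ that is trivial in $\Gamma$ and whose image in $U$ is freely homotopic to $\mu_C^{e(C)}$. Thus $\mu_C^{e(C)}$ is trivial in $\Gamma/N$, and $\rho$ induces an isomorphism $\Gamma/N \cong \Delta \times \Delta$.
\end{proof}

\section{Covers with few generators}

In this section, we deduce Theorem B. We use the theorem of Brooks and Burger that a family of finite covers of a compact Riemannian manifold or orbifold has $\lambda_1$ bounded away from $0$ if and only if its coset graphs, for a fixed finite generating set, are expanders; see \cite[\S 4.3]{Lubotzky}. In particular, if we fix generators $a,b$ of $\Delta$, then the Cayley graphs of the groups $\Delta/\Delta(\frakN)$ are expanders.

For a positive integer $q$, let $\Gamma(q)$ be the kernel of reduction modulo $q$ on $\Gamma \subset \SU(L)$.

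\begin{lem} \label{level}
Let $R>0$, and let $q>1$ be a product of distinct, sufficiently large primes $p \equiv 1 \pmod 5$. Then $\Gamma(q)$ is torsion-free, its quotient has injectivity radius at least $R$, and $N\Gamma(q)=\Gamma$.
\end{lem}

\begin{proof}
Since $\Gamma$ is cocompact, only finitely many nontrivial conjugacy classes have translation length at most $2R$, and these include the torsion classes. Each is nontrivial modulo every large prime. This gives the first two assertions.

By strong approximation, $\Gamma/\Gamma(q)=\prod_{p \mid q} \SL_4(\F_p)^2$. The group $N$ is nontrivial, since $\Delta \times \Delta$ contains $\Z^2$ and $\Gamma$ does not. A nontrivial element of $N$ is not a scalar matrix, so for large $p$ it is noncentral in each factor. A normal subgroup of a product of quasisimple groups that is noncentral in each factor is the whole group.
\end{proof}

\begin{proof}[Proof of Theorem B]
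For (a), fix $\Lambda=\Gamma(q)$ as in Lemma \ref{level}. Then $\rho(\Lambda)=\Delta \times \Delta$, and $\Lambda \cap N$ is finitely generated. Let $\frakq$ be a prime of $F$ of prime norm $p>5$, so that $G=\Delta/\Delta(\frakq) \cong \PSL_2(\F_p)$.

By Behr and Mennicke \cite{BM}, $G$ has a presentation with two generators and four relations. Lift the generators to $s,t \in \Delta$, and choose words $w_a,w_b$ in $s,t$ that are congruent to $a,b$ modulo $\Delta(\frakq)$. The four relators together with $a^{-1}w_a$ and $b^{-1}w_b$ are six elements $r_1,\dots,r_6$ that generate $\Delta(\frakq)$ as a normal subgroup. Hence the fibre product
\[ P_\frakq=\{(\alpha,\beta) \in \Delta \times \Delta : \alpha\beta^{-1} \in \Delta(\frakq)\} \]
is generated by $(a,a)$, $(b,b)$, and the $(r_i,1)$. The group $\Lambda_\frakq=\Lambda \cap \rho^{-1}(P_\frakq)$ therefore has index $\#G$ in $\Lambda$ and satisfies
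\[ \rk \Lambda_\frakq \leq \rk(\Lambda \cap N)+8. \]

The coset space $\Lambda/\Lambda_\frakq$ is $G$, on which $\Lambda$ acts through $(\alpha,\beta) \cdot g=\alpha g\beta^{-1}$. Fix a finite generating set of $\Lambda$ that contains lifts of $(a,1)$ and $(b,1)$. The coset graph then contains the Cayley graph of $G$ as a spanning subgraph. So the coset graphs are expanders, and $\lambda_1(\Lambda_\frakq \backslash \frakB^3)$ is bounded below independently of $\frakq$. The injectivity radius does not decrease in a cover, and (a) follows.

For (b), we use the theorem of Salehi Golsefidy and Varj\'u \cite{SGV}: if a finitely generated subgroup of $\GL_d(\Z)$ has connected perfect Zariski closure, then the Cayley graphs of its reductions modulo squarefree integers are expanders. This applies to $N$. Indeed $N$ is a noncentral normal subgroup of $\Gamma$, so it is Zariski dense in the almost $\Q$-simple group $\mathrm{Res}_{F/\Q}\SU(L \otimes E)$.

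Choose distinct integers $q_1 \mid q_2 \mid \cdots$ as in Lemma \ref{level}, and put $G_i=\Gamma/\Gamma(q_i)$. Choose a decreasing chain $\Delta_i=\Delta(\frakN_i)$ with $m_i=[\Delta:\Delta_i] \geq \#G_i \cdot \rk N+2$, and let
\[ \Gamma_{(i)}=\Gamma(q_i) \cap \rho^{-1}(\Delta_i \times \Delta_i). \]
These groups are normal and torsion-free, and their intersection is trivial. Since $N\Gamma(q_i)=\Gamma$, we have $\Gamma/\Gamma_{(i)}=G_i \times (\Delta/\Delta_i)^2$, and $N$ maps onto the first factor. If an irreducible representation of this product is nontrivial on $G_i$, then the generators of $N$ move every unit vector by a definite amount. If it is nontrivial, but trivial on $G_i$, then lifts of the generators of $\Delta \times \Delta$ do so. This gives the uniform spectral gap. Finally, $\Gamma_{(i)}$ is an extension of $\Delta_i \times \Delta_i$ by $N \cap \Gamma(q_i)$, so Schreier's formula gives
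\[ \rk \Gamma_{(i)} \leq \#G_i \cdot \rk N+2(m_i+1) \leq 3m_i \leq (\#G_i \cdot m_i^2)^{1/2}=[\Gamma:\Gamma_{(i)}]^{1/2}. \]

For (c), we follow Mihailova \cite{Mihailova}. Given a finite presentation of a group $Q$, we can compute a surface subgroup $\Sigma$ of finite index in $\Delta$ with genus at least the number of generators, a surjection $\Sigma \to Q$, and finitely many normal generators for its kernel. As above, these give generators for the fibre product $P_Q \subset \Sigma \times \Sigma$. Lifting them and adjoining a fixed generating set of $N$, we obtain generators for $H_Q=\rho^{-1}(P_Q)$.

Now $H_Q$ is a lattice if and only if it has finite index in $\Gamma$, which happens if and only if $Q$ is finite. Moreover, for $\sigma \in \Sigma$, a lift of $(\sigma,1)$ lies in $H_Q$ if and only if $\sigma$ is trivial in $Q$. The two assertions follow from the theorems of Adian-Rabin and Novikov-Boone \cite[Chapter IV]{LS}.
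\end{proof}

\section{Shimura curves covering a curve of genus two}

In this section, we prove Theorem C. Only the surface $X_2$ is needed.

Let $\delta_0,\delta_1,\delta_{-1} \in \Delta$ be the standard generators, rotations through $2\pi/5$ about points above $0,1,-1$. Define $\chi:\Delta \to \F_5$ by $\chi(\delta_0)=2$ and $\chi(\delta_{\pm1})=-1$. The kernel of $\chi$ uniformizes the cyclic cover $\eta^5=z^2/(z^2-1)$ of $\PP^1$. With $x=-1/\eta$ and $y=1/z$, this is the curve $y^2=x^5+1$.

\begin{lem} \label{congruence}
Let $\psi:Z \to \PP^1$ be a conic bundle with singular values $0,1,-1$. Then the composite $\frakB^2 \to Z \to \PP^1$ lifts to a map from $\frakB^2$ to the curve $y^2=x^5+1$, and this map is invariant under every $g \in \UU(L_2)$ with $g \equiv 1 \bmod \frakp^2$.
\end{lem}

\begin{proof}
We may assume that the singular fibres are those in (\ref{conics}), with $\ell_{12}+\ell_{34}$ over $0$. As at the end of \S 2, the map $\psi$ lifts to $\frakB^2 \to \frakH$, equivariantly for a homomorphism $\rho_\psi:\Gamma_2 \to \Delta$. The singular fibres are reduced, so $\rho_\psi(r_x)$ is conjugate to $\delta_b$ if the line of the root $x$ lies over $b$. If that line is a section, then $\rho_\psi(r_x)=1$. Let $t=(1,1,-1,-1,0) \in W$. By the last row of Table 1, in all cases
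\[ \chi(\rho_\psi(r_x))=2+2(t,x)^2. \]

On the other hand, for $g=1+(\zeta-1)A \in \UU(L_2)$ of level $\frakp$, put
\[ \theta(g)=2\tr A+2(At,t) \in \F_5. \]
This is a homomorphism, and it vanishes when $g \equiv 1 \bmod \frakp^2$. It also vanishes on the scalar $\zeta$, since $2 \cdot 3+2 \cdot 2=0$, so it is defined on $\Gamma_2$. We have $\theta(r_x)=2+2(t,x)^2$. The reflections generate $\Gamma_2$, so $\chi \circ \rho_\psi=\theta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem C]
After applying the automorphism of $F$ if necessary, $B$ is split at the given real place. Write $B$ as the cyclic algebra $(E/F,\beta)$. Then $\beta$ has the same signs as $\varepsilon$, and the group $B^1$ of elements of reduced norm $1$ is the special unitary group of the Hermitian plane $\la 1,-\beta \ra$. The space $\la 1,-\beta,\varepsilon/\beta \ra$ has the same determinant and signatures as $L_2 \otimes E$, so the two are isometric by Landherr's theorem.

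Thus $B^1$ embeds in $\SU(L_2 \otimes E)$ and preserves a disc $\frakH \subset \frakB^2$. The elements of $B^1$ that preserve $L_2$ and are $\equiv 1 \bmod \frakp^2$ form a congruence subgroup. Let $Y$ be the corresponding Shimura curve. Its image in $Z$ is a curve. The classes of the five conic bundles add up to the ample class $-2K_Z$, so one of the bundles is nonconstant on this curve. Lemma \ref{congruence} now gives a nonconstant map from $Y$ to $y^2=x^5+1$.
\end{proof}

\section{Comments}

We end with the limits of these results.

Theorem C applies whenever no prime dividing the discriminant of $B$ splits in $\Q(\zeta)$, so it covers infinitely many commensurability classes. By \cite{LMR}, all but finitely many of them contain no congruence group of genus two. For those classes, the map onto $y^2=x^5+1$ is not induced by any inclusion of Fuchsian groups. The construction gives infinitely many sources, but it does not give infinitely many targets.

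Theorems A and B concern one commensurability class in complex dimension three, and we do not know whether they have analogues in dimension two. The evident candidate fails at a specific point. Two conic bundles give a surjection $\Gamma_2 \to \Delta \times \Delta$, but the line over the graph carries a reflection in the kernel, and a surface has no second section with which to apply the argument of \S 3.

Finally, the covers in Theorem B are built from congruence subgroups of $\Delta$, and they need not be congruence covers of $X$. The theorem shows that a spectral gap alone cannot give a Selberg-Zograf bound in terms of the rank for ball quotients. It does not decide whether the rank of the congruence subgroups of $\Gamma$ grows linearly with the index.

\end{document}
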